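# Riesz bases of exponentials on polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar polygon, not necessarily convex or connected, has a Riesz basis of exponentials with real frequencies if and only if it can be cut into finitely many polygons and reassembled by translations into a square. In every dimension we prove the necessary condition that facets with opposite outer normals have equal total area.

## 1. Introduction

Write $e(t)=e^{2\pi i t}$. A bounded set $\Omega\subset\mathbb R^d$ has an *exponential Riesz basis* if, for some $\Lambda\subset\mathbb R^d$, the map $f\mapsto(\hat f(\lambda))_{\lambda\in\Lambda}$ is an isomorphism of $L^2(\Omega)$ onto $\ell^2(\Lambda)$.

A *polytope* (a *polygon* when $d=2$) is a finite union of nondegenerate closed simplices. Call it *balanced* if, for every unit vector $u$, the facets with outer normal $u$ have the same total area as those with outer normal $-u$. By the Hadwiger–Glur theorem [HG], a polygon is balanced exactly when it is equidecomposable with a square by translations.

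**Theorem 1.** *A polygon has an exponential Riesz basis if and only if it is balanced.*

**Theorem 2.** *In every dimension $d\ge2$, a polytope with an exponential Riesz basis is balanced.*

**Previous results.** Exponential Riesz bases were known for the following polygons and their affine images:

- multiple lattice tiles (Grepstad–Lev [GL1], Kolountzakis [K]);
- finite unions of axis-parallel rectangles (Kozma–Nitzan [KN2]);
- sets equidecomposable with a parallelogram, where both the translations and the sides of the parallelogram belong to a dense group $\mathbb Z\alpha+\mathbb Z^2$ (Grepstad–Lev [GL2]);
- centrally symmetric convex polygons (Debernardi–Lev [DL], following Lyubarskii–Rashkovskii [LR]).

The first set without such a basis was constructed in [KNO]. Recently Wan [W] and Ortega-Cerdà [OC] proved nonexistence criteria that cover disks and triangles. Wan's theorem includes every convex polytope with a facet parallel to no other facet. Balance was known to be necessary for *orthogonal* bases [KP].

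**What is new.** To my knowledge, both implications of Theorem 1 are new. It gives a basis for every centrally symmetric polygon, convex or not, and for every finite union of non-overlapping parallelograms in arbitrary directions. No arithmetic hypothesis is needed. Theorem 2 and Minkowski's uniqueness theorem show that a convex polytope with a basis must be centrally symmetric. We do not obtain explicit Riesz bounds, or a characterization for $d\ge3$.

**Method.** We start from the idea of [K]: decompose $L^2(\Omega)$ into finite-dimensional fibres over a torus, and choose frequencies so that finitely many determinants do not vanish. In [K] all fibres have the same dimension. Here the dimension varies, so periodic sampling leaves a kernel and a cokernel. We cancel these against each other by small almost periodic perturbations of the frequencies. This reduces the existence problem to a combinatorial game on the circle.

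The only external result on Riesz bases used in the construction is the following.

**Theorem A** (Kozma–Nitzan [KN1]). *A finite union of intervals contained in an interval of length one has an exponential Riesz basis with frequencies in $\mathbb Z$.*

Throughout, $\mathbb T=\mathbb R/\mathbb Z$ and $z=(x,y)\in\mathbb T^2$. Null sets are ignored, $\operatorname{osc}F=\max F-\min F$, and for real $t$, $\|t\|$ is the distance to $\mathbb Z$.

## 2. A polynomial model

For bounded measurable $g:\mathbb T^2\to\mathbb Z_{\ge0}$, let $\mathcal X_g$ be the Hilbert space of functions
$$\varphi(z,t)=\sum_j\varphi_j(z)t^j,\qquad \varphi_j\in L^2(\{g>j\}).$$
Put $\hat\varphi(n,t)=\int\varphi(z,t)e(-n\cdot z)\,dz$.

A *sampling set* is a set $\Sigma\subset\mathbb Z^2\times\mathbb R$ with bounded $t$-coordinates and boundedly many points over each $n$. Let $R_\Sigma\varphi=\hat\varphi|_\Sigma$. Moving the $t$-coordinates by at most $\varepsilon$ changes $R_\Sigma$ by $O(\varepsilon)$ in norm.

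A closed subspace of $\mathcal X_g$ is *good* if some $R_\Sigma$ maps it isomorphically onto $\ell^2(\Sigma)$. The function $g$ is good if $\mathcal X_g$ is good. A set $A$ is good if $1_A$ is good, that is, if $A$ has an exponential Riesz basis with frequencies in $\mathbb Z^2$.

**Lemma 1.** *Let $I,I'\subset[-\frac12,\frac12)$ be disjoint finite unions of intervals, $A\subset\mathbb T$ a finite union of arcs, and $s\in\mathbb R$. Then $(I\times\mathbb T)\cup\{x\in I',\ y-sx\in A\}$ is good.*

*Proof.* With frequency sets from Theorem A, use
$$(\Lambda_{I\cup I'}\times\Lambda_A)\cup(\Lambda_I\times(\mathbb Z\setminus\Lambda_A)).$$
These Fourier coefficients encode isomorphically the functions $\int f(x,y)e(-my)\,dy$ for $x\in I$, $m\in\mathbb Z$, and for $x\in I'$, $m\in\Lambda_A$. Those functions encode $f$ isomorphically, since $\Lambda_A$ has the same Riesz bounds on every translate of $A$. ∎

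**Lemma 2.** *(a) If $\Omega\subset\mathbb R^2$ is bounded and $g(z)=\#(\Omega\cap(z+\mathbb Z^2))$ is good, then $\Omega$ has an exponential Riesz basis.*

*(b) Let $U_z$ be a measurable family of finite-dimensional spaces of polynomials, taking finitely many values. If $g(z)=\dim U_z$ is good, then $\{\psi:\psi(z,\cdot)\in U_z\}$ is good.*

*Proof.* In (a), let $\theta=(1,\sqrt2)$ and associate to $f\in L^2(\Omega)$ the function
$$\Phi(z,t)=\sum_{p\in\Omega\cap(z+\mathbb Z^2)}f(p)e(-t\theta\cdot p),\qquad\text{so that}\qquad \hat\Phi(n,t)=\hat f(n+t\theta).$$
The numbers $\theta\cdot p$ in a fibre are uniformly bounded and uniformly separated, so their Vandermonde matrices are uniformly invertible. In (b), put $\Phi(z,t)=\psi(z,t_0+t)$, where the real number $t_0$ is not a zero of the Wronskian of any $U_z$.

In both cases write $\Phi=\sum_j c_j(z)t^j$. The coefficients with $j<g(z)$ are coordinates on the fibre, with uniform bounds, and
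$$|c_j(z)|\le \frac{C^{j+1}}{j!}\max_{i<g(z)}|c_i(z)|.$$
Hence $\Phi\mapsto\varphi=\sum_{j<g(z)}\varepsilon^jc_j(z)t^j$ is an isomorphism onto $\mathcal X_g$. For any sampling set $\Sigma$,
$$(\hat\Phi(n,\varepsilon t))_{(n,t)\in\Sigma}=R_\Sigma\varphi+O(\varepsilon\|\varphi\|).$$
Take $\Sigma$ witnessing that $g$ is good, and then take $\varepsilon$ small. ∎

The next lemma is a version of the level-set argument of [KN1].

**Lemma 3.** *If $\min(g,k)$ and $(g-k)^+$ are good, so is $g$.*

*Proof.* Let $\Sigma_1,\Sigma_2$ be the respective sampling sets. Translating $t$, assume $t\ge1$ on $\Sigma_2$. Write
$$\varphi(z,t)=\varepsilon^{k-1/2}\varphi_1(z,t/\varepsilon)+t^k\varphi_2(z,t),\qquad \varphi_1\in\mathcal X_{\min(g,k)},\quad \varphi_2\in\mathcal X_{(g-k)^+}.$$
Sample at $(n,\varepsilon t)$ for $(n,t)\in\Sigma_1$ and divide by $\varepsilon^{k-1/2}$. Sample also on $\Sigma_2$ and divide by $t^k$. The resulting operator on $(\varphi_1,\varphi_2)$ is $R_{\Sigma_1}\oplus R_{\Sigma_2}+O(\varepsilon^{1/2})$. ∎

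## 3. Perturbing the nodes

We use the following consequence of the Schur complement formula.

**(P)** If $T_0$ has closed range and the compression of $T_1$ from $\ker T_0$ to $(\operatorname{ran}T_0)^\perp$ is invertible, then $T_0+\varepsilon T_1+O(\varepsilon^2)$ is invertible for small $\varepsilon>0$.

Fix $g$ and distinct real *nodes* $t_1,\dots,t_k$. Put $d=(g-k)^+$ and $w=(k-g)^+$. A bounded **real** array $m=(m_i(n))$ defines a form
$$B_m(\psi,\chi)=\sum_{n,i}m_i(n)\hat\psi(n,t_i)\overline{\hat\chi(n,t_i)}.$$
For closed subspaces $K\subset\mathcal X_d$ and $W\subset\mathcal X_w$, we regard it as an operator $K\to W$.

Call $(K,W)$ *solvable* if there are such an array $m$, a set $D\subset\mathbb Z^2\times\{t_1,\dots,t_k\}$ and a sampling set $\Sigma$ for which
$$\begin{pmatrix}B_m&(R_D|_W)^*\\ R_\Sigma&0\end{pmatrix}:K\oplus\ell^2(D)\to W\oplus\ell^2(\Sigma)\tag{1}$$
is invertible. Informally, $m$ moves sampling points, $D$ deletes points and $\Sigma$ adds points.

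**Lemma 4.**

*(a) If $(\mathcal X_d,\mathcal X_w)$ is solvable, then $g$ is good.*

*(b) If $K$ is good, then $(K,0)$ is solvable.*

*(c) If $B_m:K\to W$ has closed range and $(\ker B_m,\,W\ominus\operatorname{ran}B_m)$ is solvable, so is $(K,W)$.*

*(d) If $R_D$ maps $W$ onto $\ell^2(D)$ and $(K,\,W\cap\ker R_D)$ is solvable, so is $(K,W)$.*

*Proof.* (a) Let $p(t)=\prod_i(t-t_i)$. Moving $\Sigma$ slightly, assume that $|p|$ is bounded below on it. Set
$$E_\varepsilon\varphi=(\hat\varphi(n,t_i+\varepsilon m_i(n)))_{n,i}.$$
After taking Fourier series, $E_0$ is fibrewise evaluation at the nodes. It has closed range and kernel $p\mathcal X_d$. Since $\sum_i f(t_i)/p'(t_i)=0$ when $\deg f\le k-2$, the orthogonal complement of its range consists of the arrays $(\hat\chi(n,t_i)/p'(t_i))$ with $\chi\in\mathcal X_w$.

On $\mathcal X_g\oplus\ell^2(D)$ consider
$$(\varphi,c)\mapsto\big(E_\varepsilon\varphi+\varepsilon(p'(t_i)c_{n,i}),\ \varepsilon R_\Sigma\varphi\big).$$
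Up to isomorphisms, the compression of its first-order term is (1). By (P), this operator is invertible for small $\varepsilon$. Thus $\Sigma$, together with the perturbed points not indexed by $D$, witnesses that $g$ is good.

(b) This is immediate.

(c), (d) Let $m',D',\Sigma$ solve the smaller pair, and let $T_1$ be (1) with these data on $(K,W)$. Apply (P) with $T_0=B_m$ in (c). In (d), apply it with $T_0=(R_D|_W)^*$, acting on an additional summand $\ell^2(D)$. Rescaling rows and columns gives (1) with data $(m+\varepsilon m',D',\Sigma)$, respectively $(m',D\cup D',\Sigma)$. In (d), $D\cap D'=\emptyset$ because $R_{D'}$ is onto when restricted to $W\cap\ker R_D$. ∎

We usually apply (c) when $B_m(\psi,\chi)=\langle P\psi,Q\chi\rangle$, with $P$ and $Q$ onto the same Hilbert space. The range is then closed, and the smaller pair is $(\ker P,\ker Q)$.

## 4. Stacking

Let $I=(-\ell,\ell)$ and $J=(-\ell',\ell')$, with $0<\ell'<\ell<1/4$.

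**Lemma 5.** *Suppose $g\ge2$ on $I\times\mathbb T$ and $g=0$ elsewhere. If $g-1_{I\times\mathbb T}-1_{(I\setminus J)\times\mathbb T}$ is good, so is $g$.*

*Proof.* Take $k=1$, $t_1=0$, $v=\ell-\ell'$ and $m_1(n)=2\cos 2\pi n_1v$. Then $B_m\psi$ is the restriction of $\psi(x+v,y,0)+\psi(x-v,y,0)$ to $|x|>\ell$. Its range is $L^2(\ell<|x|<\ell+v)$. Its kernel is given by $\psi(z,0)=0$ on $(I\setminus J)\times\mathbb T$, and is good by Lemma 2(b). The remaining cokernel $L^2(|x|>\ell+v)$ is removed by Lemmas 1 and 4(d). ∎

For bounded measurable $F:I\times\mathbb T\to\mathbb Z$, define $\operatorname{cost}F$ as the least integer $c\ge0$ for which $(c+F-\min F)1_{I\times\mathbb T}$ is good, or $\infty$ if there is none. By Lemmas 1 and 3, all larger $c$ then work too. Adding a constant to $F$ does not change its cost.

A *stacking* of $F$ onto $J$ starts with $F'=F|_{J\times\mathbb T}$ and the *pile*
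$$u=(\max F-F)1_{(I\setminus J)\times\mathbb T}.$$
It performs finitely many steps of the following two kinds, ending with $u=0$.

- **Transfer by $v=(v_1,v_2)$**, where $|v_1|\le\ell-\ell'$. Subtract $1_{\{u>0\}}(z+v)+1_{\{u>0\}}(z-v)$ from $F'(z)$. Replace $u$ by $(u-1)^+$ on the two windows $(J\pm v_1)\times\mathbb T$.
- **Discard**, allowed if $u\ne0$ and $\{u>0\}\cup\{|x|>\ell\}$ is good. Replace $u$ by $(u-1)^+$ everywhere.

The sets $\{u\ge j\}$, $j\ge1$, of the initial pile are its *layers*.

**Lemma 6.** *If a stacking with $T$ transfers produces $F'$, then*
$$\operatorname{cost}F\le3(\operatorname{cost}F'+\operatorname{osc}F+2T+1).$$

*Proof.* Put $\omega=\operatorname{osc}F$ and $r=\operatorname{cost}F'+\omega+2T+1$. We must show that $(3r+F-\min F)1_{I\times\mathbb T}$ is good. Apply Lemma 5 $r$ times, and treat the resulting function by Lemma 4 with $k=r+\omega$. Then
$$d=(r+F-\max F)1_{J\times\mathbb T},\qquad w=u+k1_{\{|x|>\ell\}}.$$

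We follow the stacking using Lemma 4(c,d), maintaining the following description. Each fibre of $K$ or $W$ consists of the polynomials in the original fibre that vanish on a certain finite set. On $J\times\mathbb T$ the fibres of $K$ have dimension $r+F'-\max F$, and on $I\times\mathbb T$ those of $W$ have dimension $u$. Here $F'$ and $u$ have their current values.

For a transfer, choose a nonreal $\zeta$ such that $\zeta,\bar\zeta$ have not been used. Choose $\mu_i$ with $\sum_i\mu_if(t_i)=f(\zeta)$ for $\deg f<k$, and put $m_i(n)=2\operatorname{Re}(\mu_ie(n\cdot v))$. Since $J\pm v_1\subset I$, all the products that occur have degree less than $k$. Therefore
$$B_m(\psi,\chi)=\int_{J\times\mathbb T}\Big(\psi(z,\zeta)\overline{\chi(z-v,\bar\zeta)}+\psi(z,\bar\zeta)\overline{\chi(z+v,\zeta)}\Big)dz.$$
Let $Z_\pm=\{z\in J\times\mathbb T:u(z\pm v)>0\}$. The form equals $\langle P\psi,Q\chi\rangle$, where $P,Q$ are the displayed evaluations into $L^2(Z_-)\oplus L^2(Z_+)$. The map $P$ is onto because the fibres of $K$ have dimension at least two. The map $Q$ is onto because the sets $(J\pm v_1)\setminus J$ are disjoint. Passing to the kernels changes the dimensions exactly as the transfer prescribes.

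For a discard, apply Lemma 4(d) with $D=\Lambda\times\{t_i\}$. Here $t_i$ is an unused node and $\Lambda$ gives a Riesz basis on the support of $W$. This lowers the dimension of each nonzero fibre of $W$ by one.

The stacking has at most $\omega$ discards. When $u=0$, use the remaining nodes in the same way to remove $W$ over $|x|>\ell$. We reach $(K,0)$, with fibre dimension
$$r+F'-\max F\ge r-\omega-2T\ge\operatorname{cost}F'.$$
This $K$ is good by Lemma 2(b). ∎

## 5. A game on the circle

Let $\Psi:\mathbb T\to\mathbb Z$ be a step function. Its *levels* are the sets $\{\Psi\ge a\}$, which we identify with their indicators. Put
$$\Phi^\tau=\Phi(\cdot+\tau)+\Phi(\cdot-\tau).$$
Fix a divisible subgroup $\Delta\subset\mathbb T$ containing $\mathbb Q/\mathbb Z$ and the jump points of $\Psi$.

Let $\mathcal M(\Psi)$ consist of the finite sums of integer constants and functions $A^\tau$, where $A$ is a level of $\Psi$ and $\tau\in\Delta$. It contains $\Psi^\tau$ and is closed under $\Phi\mapsto\Phi^\tau$. A *move* replaces $\Psi$ by $\Psi+\Phi$, with $\Phi\in\mathcal M(\Psi)$.

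**Lemma 7.** *If $\hat\Psi(1)\neq0$, finitely many moves make $\Psi$ constant.*

*Proof.* The convolution of $\Psi$ with $1+\cos2\pi\theta$ is $a+b\cos2\pi(\theta-\theta_0)$, with $b>0$. It is uniformly approximated by positive rational combinations of the $\Psi^\tau$. So after one move the top level $A$ lies in an arc shorter than $1/4$.

Next add a large multiple of $\sum_\tau A^\tau$, with $\tau$ in a fine grid of $[0,\tau_0]$. Choose $\tau_0\in\Delta$ so that the support of this sum is a half circle. That half circle becomes a level. After a rotation by an element of $\Delta$, we may thus assume that $B=(-\frac14,\frac14)$ is a level of $\Psi$.

For $0<\rho<\frac12$ let $S_\rho=1_{(-\rho,\rho)}$. Then $B^{\rho-1/4}=S_\rho+S_{1/2-\rho}$. Given any finite $R\subset\Delta\cap(0,\frac12)$ invariant under $\rho\mapsto\frac12-\rho$, we can therefore move to
$$\Psi_1=\Psi+2LH,\qquad H=\sum_{\rho\in R}S_\rho,\qquad L>\operatorname{osc}\Psi.$$
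Each $S_\rho$ with $\rho\in R$ is a level of $\Psi_1$. It suffices to choose $R$ so that $-\Psi_1\in\mathcal M(\Psi_1)$.

*Case 1: $\Psi$ is even.* Up to a constant, $\Psi$ is an integer combination of functions $S_a$. Let $R$ contain all the corresponding $a/2$. The identity $S_\rho^\tau+S_{1/2-\rho}^{\tau+1/2}=2$ shows that $\pm S_\rho^\tau\in\mathcal M(\Psi_1)$ for $\rho\in R$. Now use $2S_\rho=S_\rho^0$ and $S_a=S_{a/2}^{a/2}$.

*Case 2: $\Psi$ is not even.* Choose an open interval $U\subset(0,\frac12)\setminus\{\frac14\}$ such that $\Psi$ takes different constant values on $U$ and $-U$. Let $\Theta\subset\mathbb T$ be the dense subgroup of elements of odd order.

Choose a finite set $C\subset\Delta/\Theta$, invariant under negation and under addition of $\frac12$. Let it contain $0$ and the classes of $a/4$ and $3a/4$ for each jump point $a\in[0,1)$ of $\Psi$. Choose $\rho_0<\dots<\rho_{2m}$ in $U\cap\Delta$, with the even-indexed points in $\Theta$ and the odd-indexed points representing all of $C$. Take $R=\{\rho_i,\frac12-\rho_i\}$.

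Either all the arcs $(-\rho_i,\rho_{i+1})$ or all the arcs $(-\rho_{i+1},\rho_i)$ are levels of $\Psi_1$, according to whether $\Psi$ is larger on $U$ or on $-U$. Let $\partial\Phi\in\mathbb Z[\Delta/\Theta]$ denote the image of the jump measure of $\Phi$. Applied to these arcs, $\partial$ gives $\pm(\delta_c-\delta_0)$ for every $c\in C$. Hence $\partial\mathcal M(\Psi_1)$ contains
$$\pm(\delta_\tau+\delta_{-\tau})*(\delta_c-\delta_{c'}),\qquad c,c'\in C,\quad \tau\in\Delta.$$
The elements with $\tau=0$ generate $-2L\,\partial H$. The choice $c=3a/4$, $c'=\tau=a/4$ gives $\pm(\delta_a-\delta_0)$, and these generate $-\partial\Psi$.

Thus $\partial(\Psi_1+\Phi)=0$ for some $\Phi\in\mathcal M(\Psi_1)$. The sum of the translates of $\Psi_1+\Phi$ over a suitable finite subgroup of $\Theta$ is then constant. The nonzero elements of that subgroup form pairs $\pm\tau$, so this constant belongs to $\Psi_1+\mathcal M(\Psi_1)$. ∎

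## 6. Profiles without drift

A *profile* is a family $F_h:I\times\mathbb T\to\mathbb Z$, defined for small $h>0$, of the following form. On each interval of a fixed finite partition of $I$,
$$F_h(x,y)=\mathrm{const}(h)+\sum_{s,\gamma}a(s,\gamma)\Big\lfloor\frac{sx+\gamma}{h}-y\Big\rfloor .\tag{2}$$
Here $a$ is a finitely supported integer function on $\mathbb R^2$ with sum zero. It depends on the interval but not on $h$. The *drift* on that interval is the vector $\big(\sum_\gamma a(s,\gamma)\big)_s$. On an interval with zero drift, the oscillation of $F_h$ is bounded independently of $h$.

Let $\Gamma\subset\mathbb R$ be a countable $\mathbb Q$-subspace. Haar-almost every homomorphism $\alpha:\Gamma\to\mathbb T$ has the following properties.

- **(G1)** The numbers $e(\alpha(\gamma))$, $\gamma\in\Gamma$, are linearly independent over $\mathbb Z$. In particular, $\alpha$ is injective.
- **(G2)** $3^i\|\alpha(\gamma/3^i)\|\to\infty$ for every $\gamma\ne0$.

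Indeed, (G1) holds because a nonzero trigonometric polynomial vanishes on a null set. Property (G2) follows from the Borel–Cantelli lemma, since each $\alpha(\gamma/3^i)$ is uniformly distributed. Fix such an $\alpha$. By Kronecker's theorem, choose $h_\nu\to0$ such that $\gamma/h_\nu\to\alpha(\gamma)$ modulo one for every $\gamma\in\Gamma$.

**Lemma 8.** *Suppose a single formula (2) with zero drift holds on all of $I$, and all the numbers $\gamma$ and $s\ell$ that occur lie in $\Gamma$. Then $\operatorname{cost}F_{h_\nu}=O(1)$ as $\nu\to\infty$.*

*Proof.* Let $\Delta=\alpha(\Gamma)\oplus\mathbb Q/\mathbb Z$. The homomorphisms
$$\pi_\nu(\alpha(\gamma)+r)=\gamma/h_\nu+r$$
converge pointwise to the inclusion $\Delta\to\mathbb T$. If $\Psi$ has its jumps in $\Delta$, let $\Psi^{[\nu]}$ be obtained by moving them by $\pi_\nu$. For large $\nu$ their cyclic order is preserved. So $\Psi^{[\nu]}$ has the same values as $\Psi$, and its levels are the sets $A^{[\nu]}$.

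Up to a constant,
$$F_{h_\nu}(x,y)=\sum_{j=1}^p\Psi_j^{[\nu]}(y-s_jx/h_\nu),\tag{3}$$
where the $s_j$ are distinct and the $\Psi_j$ have their jumps in $\alpha(\Gamma)$. We eliminate $\Psi_1$ by finitely many stackings, whose oscillations and numbers of transfers are bounded in $\nu$.

*Plain stacking.* For $N=2n+1$, divide $I$ into $N$ windows of width $\beta=2\ell/N$, and let $J$ be the central one. Transfer each layer by each of the vectors
$$v_i=(i\beta,\ s_1i\beta/h_\nu),\qquad 1\le i\le n.$$
The result again has the form (3). It replaces $\Psi_1$ by $N\Psi_1$ and, for $j\ge2$, replaces $\Psi_j$ by
$$\sum_{|i|\le n}\Psi_j\big(\cdot+i\alpha((s_1-s_j)\beta)\big).\tag{4}$$
These functions still have their jumps in $\alpha(\Gamma)$. By (G2) and Weyl's criterion, their oscillations are $o(N)$ as $N\to\infty$ through powers of $3$.

*Simulating a move.* Let $\Phi\in\mathcal M(\Psi_1)$ be a sum of $C$ nonconstant terms $A^\tau$. Fix a power of three $n\ge2C$. First perform a plain stacking with a large power of three $N_0$ in place of $N$. This gives $F=N_0\Psi_1+Y$, where we suppress the arguments in (3) and $Y$ collects the terms $j\ge2$. We have $\operatorname{osc}Y\le\rho$ for an integer $\rho=o(N_0)$ independent of large $\nu$.

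Normalize $\min\Psi_1=\min Y=0$. For $1\le a\le\max\Psi_1$,
$$\{F\ge t\}=\{\Psi_1\ge a\}\qquad\text{whenever}\qquad N_0(a-1)+\rho<t\le N_0a.$$
Call these levels of $F$ *pure*. The indicators of the other levels sum to $\rho\Psi_1+Y$, up to a constant. The layers of the pile are complements of levels of $F$, so transferring a layer adds translates of the corresponding level, again up to a constant.

Put $M=N_0+2n\rho$, a multiple of $n$. For each term $A^\tau$ of $\Phi$, reserve $M/n$ pure layers corresponding to $A$. This is possible because $CM/n\le N_0-\rho$ for large $N_0$. Now stack with $2n+1$ windows, treating the layers in order:

- transfer each non-pure layer by $v_1,\dots,v_n$;
- transfer each layer reserved for $A^\tau$ by the vectors $v_i+(0,\pi_\nu\tau)$;
- discard each remaining layer, as Lemma 1 allows.

The components $j\ge2$ change as in (4). The first component becomes
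$$N_0\Psi_1+2n\rho\Psi_1+M\Phi=M(\Psi_1+\Phi).$$

*Conclusion.* By (G1), the original $\Psi_1$ is constant or has $\hat\Psi_1(1)\neq0$. A winning sequence of moves for a function scales to one of the same length for any positive integer multiple of it. Lemma 7 therefore lets us make $\Psi_1$ constant. The other components keep their jumps in $\alpha(\Gamma)$, and $\ell$ is only divided by integers. Induction on $p$ and Lemma 6 finish the proof, since a constant has cost zero. ∎

**Lemma 9.** *Let a profile have zero drift, with partition points $\pm x_1,\dots,\pm x_m$, where $0<x_1<\dots<x_m=\ell$. Then, along some sequence $h\to0$,*
$$\operatorname{cost}F_h\le 8m\operatorname{osc}F_h+O(1).$$

*Proof.* Put $\omega=\operatorname{osc}F_h$, $A_1=\{|x|<x_1\}$ and $A_i=\{x_{i-1}<|x|<x_i\}$ for $i\ge2$. On $|x|<x_i$, define $F_i$ to be $F_h$ on $A_i$ and the constant $\max_{A_i}F_h$ elsewhere.

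For $i\ge2$, divide $(x_{i-1},x_i)$ into equal windows shorter than $2x_{i-1}$. Stack $F_i$ onto the central interval of the same width, using the vectors $(c,0)$, where $c$ runs through the centres of the windows. All but $O(1)$ layers are full or empty on each of the two strips of $A_i$. Discard those layers and transfer the others.

Up to a constant, the result is $\sum_c\big(F_h(x+c,y)+F_h(x-c,y)\big)$. This is a single formula with zero drift, and so is $F_1$. Choose one $\Gamma$ for these $m$ formulas. Lemmas 6 and 8 give
$$c_0:=\max_i\operatorname{cost}F_i\le3\omega+O(1).$$

Put $r=c_0+\omega+1$ and start from $(2mr+F_h-\min F_h)1_{I\times\mathbb T}$. For each $i<m$, apply Lemma 5 $r$ times with $\ell'=x_i$. The resulting function is at least $c_0$ on $A_m$. Its minimum on $A_i$ exceeds its maximum on $A_{i+1}$ by at least $c_0$.

Split it by Lemma 3 at these maxima. The pieces have the form $(c+F_i-\min F_i)1_{\{|x|<x_i\}}$ with $c\ge c_0$, so they are good. Thus $\operatorname{cost}F_h\le2mr$. ∎

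## 7. Balanced polygons have Riesz bases

Let $\Omega$ be a balanced polygon.

### Step 1. The lattice

By the divergence theorem, $2|\Omega|=\sum_E|E|\,n_E\cdot p_E$, where $E$ runs over the edges, $n_E$ is the outer normal and $p_E\in E$. So the edges of some direction make a nonzero total contribution. Rotate so that they are vertical.

Write the length of the vertical section at abscissa $X$ as $S(X)+S_1(X)$, where $S$ is a step function and $S_1$ is continuous and piecewise linear. By balance, both can be taken compactly supported. The integral of $S$ is the contribution just mentioned.

Choose $\sigma=\pm1$ so that $V_0(x)=\sigma S(\sigma x)$ has negative integral. After translating and stretching the $X$-axis, the convex hull of $\{V_0<0\}$ is $[0,1]$. Let $X_i$ be the abscissae of the endpoints of the edges. They include $0$ and $\sigma$.

Choose the following parameters in order, using Dirichlet's theorem in 1 and 4.

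1. A large even integer $q'$ with $\|q'X_i\|<\eta:=1/(4\cdot\#\text{edges})$ for all $i$.
2. A large odd integer $q$. Put $R=(q-q'-1)/2$.
3. A number $\kappa>0$ with $(q+1)\kappa<\min\big(1,\min_{V_0<0}|V_0|\big)$.
4. A large integer $M$ from a sequence along which all $\|MX_i\|\to0$. Define $b$ by $1/b=M+\sigma q'/q$.
5. A small $h>0$.

Constants denoted by $C$ or $O(\cdot)$ are independent of $M$ and $h$. Those in $O_b(\cdot)$ may depend on $M$.

Let
$$g(x,y)=\#\{(l,j)\in\mathbb Z^2:(b(x+l),h(y+j))\in\Omega\}.$$
By Lemma 2(a) and affine invariance, it suffices to prove that $g$ is good.

The function $\sum_lS(b(x+l))$ has its jumps among the points $X_i/b$ modulo one. Up to a constant, it is therefore a function $V$ obtained from $V_0(qx/q')$ by moving the jumps by $o(1)$ as $M\to\infty$. The jumps at $0$ and $q'/q$ do not move. Our choices ensure the following.

- **(V1)** The set $\{V<0\}$ has hull $[0,q'/q]$, and its components are longer than $1/q$.
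- **(V2)** $\sum_{l=0}^{q-1}V(x+l/q)\le-1$. Indeed, this sum differs from $q'\int V_0$ by a quantity bounded in terms of $V_0$.
- **(V3)** $V$ is supported in an interval of length less than $L/q$, where $L$ depends only on $V_0$ and $q'$, and $R\ge L+q'$.

Since $\hat S_1(\xi)=O(\xi^{-2})$, Poisson summation gives $\sum_lS_1(b(x+l))=\mathrm{const}+O(b)$. Hence, for small $h$, there is an integer $k$ with
$$hk=|\Omega|/b+O(1),\qquad h(g-k)=V(x)+\kappa+O(b).\tag{5}$$
We use Section 3 with this $k$.

### Step 2. Folding onto one strip

Let $I=\big((q'+R)/q,\ (q'+R+1)/q\big)$. For $z\in I\times\mathbb T$, consider the *sites* $z_l=z+(l/q,0)$, $0\le l<q$. Write $\psi_l=\psi(z_l,\cdot)$ and $\chi_l=\chi(z_l,\cdot)$.

Call a site positive or negative according to the sign of $g-k$. By (5) and (V1), the negative sites have $R+1\le l\le R+q'$, and both extreme values occur. We have $V=0$ at $z_0$. By (V2),
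$$E(z):=-\sum_{l\ne0}(g(z_l)-k)>0.$$
By (5), $k$ exceeds both $\max E$ and $\max d+\max w$.

Let $\mathcal L_j$, $0<|j|\le R$, be linear functionals on the polynomials of degree less than $k$. Consider the fibre form and the functionals
$$B(\psi,\chi)=\sum_{j,l}\mathcal L_j(\psi_{l+j}\chi_l^*),\qquad \rho_i(\chi)=\sum_le(-il/q)\chi_l(t_i),$$
where $*$ conjugates coefficients. The form does not involve $\psi_0$, since $z_0$ is more than $R$ steps from every negative site.

**Claim.** There are distinct real nodes, and functionals satisfying $\mathcal L_{-j}(t^a)=\overline{\mathcal L_j(t^a)}$, such that for every $z$ the map
$$\big((\psi_l)_{l\ne0},c\big)\mapsto B\psi+\sum_{i=1}^{E(z)}c_i\rho_i^*\tag{6}$$
is a bijection onto the space of all $(\chi_l)$.

*Proof.* There are only finitely many patterns $(g(z_l))_l$. For each, (6) is a square matrix whose determinant is a polynomial in the nodes and the numbers $\mathcal L_j(t^a)$. The parameters satisfying the reality conditions are Zariski dense among all complex parameters. As in [K], it suffices to show that each determinant is a nonzero polynomial. For this purpose the $\mathcal L_j$ may be chosen independently.

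Take one $\mathcal L_j$ to be evaluation at a new real point, and the others zero. Passing to kernel and cokernel lowers both dimensions by one for each pair consisting of a positive site $l+j$ and a negative site $l$, provided both dimensions are still nonzero. *Using the shift $j$* means repeating this step until no such pair remains.

First use all shifts with $L<|j|\le R$. The positive sites involved have $V=0$. By the choice of $\kappa$, their total dimension is less than that of any one negative site, so they are all exhausted. In particular, every positive site $l\ne0$ more than $L$ steps from $[R+1,R+q']$ is exhausted.

Every remaining positive site $l\neq0$ is now within $R$ steps of every negative site. Use all the shifts. Since $E(z)>0$, all positive sites $l\neq0$ are exhausted.

The remaining cokernel has dimension $E(z)$. At each site it has a basis of monic polynomials of distinct degrees. List all these basis elements in order of degree, and let the $a$-th have site $l_a$ and degree $d_a$. The top homogeneous part of the determinant of the $\rho_i$ in this basis is
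$$\det\big(e(-il_a/q)\,t_i^{d_a}\big)_{i,a}.$$
Its coefficient of $\prod_it_i^{d_i}$ is a product of determinants $\det(e(-il/q))$, each with consecutive values of $i$ and distinct values of $l$. These are nonzero Vandermonde determinants.

So the $\rho_i$ are coordinates on the remaining cokernel for suitable real nodes. Applying (P) backwards through the steps gives functionals $\mathcal L_j$ for which (6) is invertible. ∎

Write $\mathcal L_j(f)=\sum_i\mu_{ij}f(t_i)$ and set $m_i(n)=\sum_j\mu_{ij}e(n_1j/q)$. This array is real, and $B_m$ is the integral of the fibre form over $I\times\mathbb T$. It has closed range because there are finitely many patterns.

Lemma 4(c) reduces us to the pair $(K,W)$, where $K=\mathcal X_{d1_{I\times\mathbb T}}$ and the fibre of $W$ over $z$ has coordinates $\rho_1,\dots,\rho_{E(z)}$.

Partition $I$ at the points congruent to some $X_i/b$ modulo $1/q$. We impose $\rho_i=0$ on $W$ successively for $i=1,2,\dots,\max E$. At stage $i$, the functional $\rho_i$ maps the current $W$ onto $L^2(A_i)$, where $A_i=\{E\ge i\}$. Moreover,
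$$\hat\chi(n,t_i)=\widehat{\rho_i\chi}(n)\qquad\text{if } n_1\equiv i\pmod q.$$

- If $A_i$ is a union of strips of the partition, then Theorem A, rescaled, gives it a Riesz basis with frequencies in $(i+q\mathbb Z)\times\mathbb Z$. Apply Lemma 4(d).
- Otherwise take $m_i(n)=q\,1_{\{n_1\equiv i\ (q)\}}$, and zero at the other nodes. The form is $\int_{I\times\mathbb T}\psi(z,t_i)\overline{\rho_i\chi(z)}\,dz$. Apply Lemma 4(c), which also imposes $\psi(z,t_i)=0$ on $A_i$.

By (5), $E$ oscillates by at most $Cb/h$ on each strip. So the second case occurs at most $Cb/h$ times. In particular, for large $M$ the fibres of $K$ never vanish, as that case requires.

We end with $W=0$. The fibres of $K$ then have dimension
$$F_h(z)=\sum_{l=0}^{q-1}g(z_l)+(\text{a constant on each strip}),\qquad |F_h-\kappa/h|\le Cb/h.\tag{7}$$
Translate $I$ to $(-\ell,\ell)$, where $\ell=1/(2q)$. By Lemmas 2(b) and 4, it remains to arrange that
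$$\operatorname{cost}F_h\le\min F_h.\tag{8}$$

### Step 3. Removing the drift

The sum in (7) counts the points of a translate of $(b/q)\mathbb Z\times h\mathbb Z$ in $\Omega$. Counting along vertical lines shows that $F_h$ is a profile. For each edge direction, its drift is the number of crossings of these lines with upper edges, minus the number with lower edges.

An edge of horizontal length $\lambda$ has $q\lambda/b$ crossings on average, and the actual number differs from this by at most one. **By balance**, the drift has integral zero and takes values in a finite set independent of $M$.

Each $\xi_i=qX_i/b$ is within $\eta$ of an integer. In these units, the vertical lines corresponding to the centre of $I$ are at the half-integers. So the centre is not a partition point. Each coordinate of the drift there is an integer of modulus at most $2\eta\cdot\#\text{edges}<1$, and hence is zero.

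Symmetrize the partition, obtaining points $\pm x_i$ with $0<x_1<\dots<x_m=\ell$. The number $m$ is bounded, and the lengths of the intervals are bounded below, independently of large $M$. To see the latter, consider
$$\xi_i\pm\xi_j=(qM+\sigma q')(X_i\pm X_j)\pmod 1.$$
If $X_i\pm X_j$ is irrational, this has a nonzero limit. If it is rational, this lies in a fixed finite group.

For $i\ge2$, let $L_i=x_i-x_{i-1}$, and let $D_i$ be the sum of the drifts on $(x_{i-1},x_i)$ and on its mirror image. Then $\sum_iL_iD_i=0$. The nonnegative solutions of this equation form one of finitely many rational polyhedral cones. Therefore
$$L_i=\sum_j\lambda_jn_{ji},\qquad \lambda_j\ge0,\quad n_{ji}\in\mathbb Z_{\ge0},\quad \sum_in_{ji}D_i=0,$$
where the number of terms and the integers $n_{ji}$ are bounded independently of $M$.

Fix a small $\beta>0$, independent of $M$, and write $\lambda_j=m_j\beta+r_j$ with $m_j\in\mathbb Z_{\ge0}$ and $0\le r_j<\beta$. Cut $(x_{i-1},x_i)$ into $\sum_jm_jn_{ji}$ *long* pieces of length $\beta$ and, for each $j$, $n_{ji}$ *short* pieces of length $r_j$. Cut $(\beta/2,x_1)$ into long pieces and at most one short piece. Since $\beta$ is small, we can place each short piece between two long ones.

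Stack $F_h$ onto $J=(-\beta/2,\beta/2)$. For each piece, with centre $c$, transfer by $(c,0)$ until the pile vanishes on that piece and on its mirror image. Treat all the long pieces first. The window of a short piece then contains nothing else of the pile.

This uses at most $Cb/h$ transfers. It produces a profile $F_h'$ with $\operatorname{osc}F_h'\le Cb/h$, whose drift at $x$ is
$$\sum_j\big(m_j+1_{\{|x|<r_j/2\}}\big)\sum_in_{ji}D_i=0.$$
Its partition is symmetric, has boundedly many points, and does not contain $0$. By Lemmas 9 and 6, along some sequence $h\to0$,
$$\operatorname{cost}F_h\le Cb/h+O_b(1).$$
By (7), $\min F_h\ge(\kappa-Cb)/h$. Take $M$ large, and then take $h$ small in that sequence. This gives (8), so $\Omega$ has an exponential Riesz basis. ∎

## 8. Proof of Theorem 2

We adapt the stationary projection method of Ortega-Cerdà [OC]. Where his argument finds strictly nested projections, we compare dimensions by a mass transport argument.

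Suppose $\Lambda$ gives a Riesz basis for the polytope $\Omega$. After a similarity, $\Omega\subset(0,1)^d$ and the normal in question is the last coordinate vector $e_d$. Write points as $(x,y)\in\mathbb T^{d-1}\times\mathbb T$, and identify $L^2(\mathbb T^d)$ with $\ell^2(\mathbb Z^d)$.

**A local projection.** Choose $\rho\in C_c^\infty((0,1)^d)$ equal to one near $\Omega$. The operator
$$Sc=\rho\sum_\lambda c_\lambda e(\lambda\cdot{})$$
is bounded and bounded below. Since $\Lambda$ is separated, the matrix of $SS^*$ decays rapidly off the diagonal. The projection $Q$ onto $\operatorname{ran}S$ is a continuous function of $SS^*$, so it is a norm limit of band matrices.

Let $P_s$ be multiplication by $1_{\Omega+se_d}$. For small $s$, it maps $\operatorname{ran}Q$ onto $\operatorname{ran}P_s$ with uniformly bounded inverse. For orthogonal projections this is equivalent to
$$\|P_s-Q\|\le c<1.$$

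Let $\mathcal Q$ be the compact entrywise closure of the shifts $(Q(n+r,n'+r))_{n,n'}$, $r\in\mathbb Z^d$. Multiplying entries by Fejér weights in $n-n'$ is contractive, and these truncations converge in norm uniformly on $\mathcal Q$. Thus each $\omega\in\mathcal Q$ is a projection with $\|P_s-\omega\|\le c$. Choose an ergodic shift-invariant probability measure on $\mathcal Q$. Let $V$ denote the shift by $e_d$, and $H_j$ the shift by $(j,0)$.

**A representation.** Fix $a\in\mathbb T$. On $\mathcal K=L^2(\mathcal Q;\ell^2(\mathbb Z^{d-1}))$ put $Uf=e(a)f\circ V^{-1}$. For a bounded, measurable, shift-covariant family $A_\omega$ of matrices with a common bandwidth, define
$$(\pi(A)f)(\omega,j)=\sum_{l,m}A_\omega\big((j,0),(l,m)\big)\,(U^{-m}f)(\omega,l).$$
This is a $*$-homomorphism, and $\|\pi(A)\|\le\sup_\omega\|A_\omega\|$. For the inequality, apply $A_\omega$ to $(U^{-m}f)(\omega,l)1_{\{|m|\le N\}}$, integrate the squared norm, divide by $2N+1$, and let $N\to\infty$.

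So $\pi$ extends to uniform limits, and the family $A_\omega=\omega$ gives a projection $\tilde Q$. Write $U=e(Y)$, with $Y$ taking values in $\mathbb T$. Then $\pi$ sends multiplication by a trigonometric polynomial $p(x,y)$ to $p(x,Y)$.

For all but countably many $s$, the boundary of $\Omega+se_d$ is null for the joint spectral measure of $(x,Y)$. Indeed, $x$ has Lebesgue spectrum in a separate tensor factor, so only horizontal facets at atoms of $Y$ can carry mass. For such small $s$, Fejér approximation gives
$$\|1_{\Omega+se_d}(x,Y)-\tilde Q\|\le c.$$

Let $s\to0$ from either side. The strong limits are $\Pi_0+\Pi_+$ and $\Pi_0+\Pi_-$. Here $\Pi_0=1_{\operatorname{int}\Omega}(x,Y)$, and $\Pi_\pm$ is the spectral projection of the union of the facets with outer normal $\pm e_d$.

Both limits are within $c$ of $\tilde Q$. Hence $\Pi_\pm$ maps $\operatorname{ran}\tilde Q\cap\ker\Pi_0$ isomorphically onto $\operatorname{ran}\Pi_\pm$. By polar decomposition, the von Neumann algebra generated by these projections contains an operator $W$ with
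$$W^*W=\Pi_+,\qquad WW^*=\Pi_-.$$
Let $\mathcal I$ be the $\sigma$-algebra of $V$-invariant sets. Like every $\pi(A)$, the operator $W$ commutes with $L^\infty(\mathcal I)$ and with the unitaries $(T_jf)(\omega,l)=f(H_j\omega,l-j)$.

**Counting dimensions.** Every eigenvalue of $V$ has a unimodular eigenfunction. To construct one, normalize an eigenfunction on its $V$-invariant support and patch together its horizontal translates. By ergodicity their supports cover $\mathcal Q$.

It follows that the atoms of $Y$ form a coset $a+G$ of a group $G$ independent of $a$. The eigenspace in $L^2(\mathcal Q)$ at an atom $y$ is $u_yL^2(\mathcal I)$, with $|u_y|=1$.

Let $y,y'$ run over the finitely many heights of horizontal facets that lie in $a+G$, and put $f_{j,y}=u_y\otimes\delta_j$. These vectors are orthonormal for the conditional inner product
$$\langle f,f'\rangle_{\mathcal I}=\mathbb E\big[\langle f,f'\rangle_{\ell^2}\mid\mathcal I\big].$$
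Their closed span over $L^\infty(\mathcal I)$ contains the ranges of $\Pi_\pm$. Also, $T_jf_{l,y}$ equals $f_{l+j,y}$ times a unimodular $\mathcal I$-measurable function. Consequently
$$\sum_y\|Wf_{0,y}\|^2=\sum_{y,y',j}\mathbb E|\langle Wf_{0,y},f_{j,y'}\rangle_{\mathcal I}|^2
=\sum_{y,y',j}\mathbb E|\langle f_{-j,y},W^*f_{0,y'}\rangle_{\mathcal I}|^2=\sum_{y'}\|W^*f_{0,y'}\|^2 .$$

The left side is $\sum_y\langle\Pi_+f_{0,y},f_{0,y}\rangle$, the total area of the facets with normal $e_d$ and height in $a+G$. The right side is the corresponding area for $-e_d$. Summing over the finitely many cosets that contain facet heights proves Theorem 2. Together with Section 7, this proves Theorem 1. ∎
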